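\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\clif}{\mathcal{C}}
\newcommand{\rca}{\mathsf{H}}
\newcommand{\ama}{\mathsf{A}}
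\newcommand{\HCR}{H^2_{\mathrm{CR}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ltimesd}{\otimes^{\mathbf{L}}}

\title{Dunkl deformations of quantised symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite group $G$ acting on a smooth affine symplectic variety $X$, we consider the quantisations of the skew group algebra $\cO(X)\rtimes G$. Symplectic reflection algebras are examples, and so are the central quotients of the Dunkl angular momentum algebra.

We show that these quantisations are classified by power series with coefficients in the second Chen--Ruan cohomology group of $X/G$, and that the deformations of each of them are unobstructed. This proves a conjecture of Dolgushev and Etingof. The classification extends to certain singular and non-affine varieties, including all symplectic resolutions of affine varieties. As an application we prove that, in dimension at least five, the Dunkl parameters and the central character give the universal deformation of the angular momentum algebra and of the total angular momentum algebra.
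\end{abstract}

\section{Introduction}

The angular momentum operators $x_i\partial_j-x_j\partial_i$ still close into an algebra when the partial derivatives are replaced by the Dunkl operators of a finite reflection group $W$. This is the Dunkl angular momentum algebra of Feigin and Hakobyan \cite{FH15}. Its counterpart for a particle with spin is the Dunkl total angular momentum algebra, the supercentraliser of a copy of $\mathfrak{osp}(1|2)$ containing the Dunkl--Dirac operator \cite{DOV18,Os21}. Each of them deforms one member of a Howe dual pair (see \cite{CD20}), and Calvert, De Martino and Oste \cite{CDO24} proved that the centre of the second is a polynomial ring in one variable. These algebras are constructed by explicit formulas from a rational Cherednik algebra. The formulas do not say which feature of the classical algebra allows it to be deformed, nor whether Dunkl operators produce all of its deformations. Both questions belong to a general problem about symplectic orbifolds, which we solve in this article.

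Once the Casimir element is given a non-zero value, the classical angular momenta form a coadjoint orbit of the orthogonal group, on which $W$ acts. Consider, more generally, a smooth affine symplectic variety $X$, a finite group $G$ of symplectic automorphisms of $X$, and a $G$-equivariant quantisation $Q$ of $\cO(X)$ over $\bbc[[\hbar]]$. Put $K=\bbc((\hbar))$ and $Q_K=Q[\hbar^{-1}]$. Dolgushev and Etingof \cite{DE05} proved that the Hochschild cohomology of $Q_K^G$, or equivalently of $Q_K\rtimes G$, is the Chen--Ruan cohomology \cite{CR04} of $X/G$ as a graded vector space, as had been predicted in \cite{GK04}. In degree two one finds $H^2(X,\bbc)^G$, together with one further class for each $G$-orbit of pairs $(g,F)$, where $F$ is a component of codimension two of the fixed locus of $g$. The Dunkl parameters are classes of this second kind. Dolgushev and Etingof conjectured that these first order deformations are always unobstructed, so that $Q_K^G$ has a universal deformation parametrised by the whole of $\HCR(X/G)\otimes K$.

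The conjecture is automatic when the third Chen--Ruan cohomology group vanishes. For a linear action the universal deformation is given by the symplectic reflection algebras of Etingof and Ginzburg \cite{EG02}. For cotangent bundles, with an action lifted from the base, it is given by Etingof's global Cherednik algebras \cite{Et17} (see also \cite{Vi19}). Halbout and Tang \cite{HT12} constructed the expected deformations for $C^\infty$ orbifolds with stabilisers of order two. These constructions use a linear structure or some form of Dunkl operator, and to our knowledge the general case has remained open.

Our main result (Theorem \ref{t:unobs} and Corollary \ref{c:DE}) is a proof of the conjecture for all $X$, $G$ and $Q$. We also classify all quantisations of $\cO(X)\rtimes G$, most of which are not skew group algebras. They are in bijection with the series in $[\omega]+\hbar\HCR(X/G)[[\hbar]]$, where $\omega$ is the symplectic form (Theorem \ref{t:class}), and the deformations of every one of them are unobstructed. For the classification, $X$ may have singularities in codimension four, and instead of being affine it need only satisfy $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. We then return to angular momenta. In dimension $d\geq5$, the Dunkl parameters and the value of the central element give the universal deformation of the angular momentum algebra (Theorem \ref{t:AMA}) and of the total angular momentum algebra (Corollary \ref{c:TAMA}). All our deformations are formal and algebraic; we do not treat $C^\infty$ manifolds.

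The proofs rest on Theorem \ref{t:McKay}. Remove from $X/G$ the strata of codimension at least four, and let $Y$ be the minimal resolution of what remains. We show that the deformations of $\cO(X)\rtimes G$ are in bijection with the non-commutative deformations of the smooth symplectic variety $Y$. The quantisations of $Y$ are known from the work of Bezrukavnikov and Kaledin \cite{BK04}.

Several ideas here come from earlier work. Namikawa \cite{Na11} studied Poisson deformations by resolving the singularities of codimension two, and Losev \cite{Lo22} classified the filtered quantisations of conical symplectic singularities by means of terminalisations. In the linear case, Losev \cite{Lo12} obtained symplectic reflection algebras as endomorphism algebras of deformed Procesi bundles, and this is one direction of our bijection. That deformations should correspond under a derived equivalence is a principle developed in \cite{Ke03,LV05,To09}, and applied to the McKay correspondence for surfaces in \cite{Ka24}. In our situation $X/G$ need not have a crepant resolution, and there is in general no derived equivalence between $Y$ and the orbifold. The point is that every deformation comes from $Y$ nonetheless.

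The paper is organised as follows. Section \ref{s:prelim} fixes the conventions on deformations and orbifolds and recalls the period map. Section \ref{s:epi} shows that deformations extend uniquely along homological epimorphisms. In Section \ref{s:McKay} we construct $Y$ and compare the two deformation problems. Section \ref{s:main} contains the classification of quantisations and the proof of the conjecture, and Section \ref{s:dunkl} treats the angular momentum algebras.

\section{Preliminaries}\label{s:prelim}

Algebras are associative and unital, varieties are complex, and sheaves of algebras are taken in the Zariski topology. The letter $R$ denotes a complete Noetherian local $\bbc$-algebra with maximal ideal $\fm$ and residue field $\bbc$.

\subsection{Deformations}

\begin{definition}
Let $F$ be an algebra or a sheaf of algebras. If $R$ is Artinian, a \textbf{deformation} of $F$ over $R$ is a flat $R$-algebra (or sheaf of such) $F_R$ with an identification $F_R/\fm F_R=F$. In general, it is the limit of a compatible system of deformations over the rings $R/\fm^n$. Isomorphisms of deformations are required to reduce to the identity of $F$.
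\end{definition}

We use three standard facts.
\begin{itemize}
\item[(D1)] A homomorphism between deformations of $F$ which reduces to the identity is an isomorphism.
\item[(D2)] An idempotent of an algebra $F$ lifts to any deformation. Two lifts are conjugate by a unit congruent to $1$ modulo $\fm$.
\item[(D3)] If $\cF_R$ is a deformation of a sheaf $\cF$ and $H^1(U,\cF)=0$, then $\cF_R(U)$ is a deformation of $\cF(U)$, whose formation commutes with base change in $R$.
\end{itemize}
For (D3), one shows by induction on the length that $H^1(U,\cF_R\otimes_RN)=0$ for every $R$-module $N$ of finite length. Hence $N\mapsto H^0(U,\cF_R\otimes_RN)$ is exact on such modules.

Now let $F_\hbar$ be a deformation of an algebra $F$ over $\bbc[[\hbar]]$ and put $F_K=F_\hbar[\hbar^{-1}]$. Hochschild cochains of $F_K$ are always taken to be continuous. Thus an $n$-cochain is a $\bbc[[\hbar]]$-multilinear map $F_\hbar^{\,n}\to F_\hbar$ multiplied by an integer power of $\hbar$.

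\begin{definition}
A deformation of $F_K$ over $K[[\tau_1,\dots,\tau_N]]$ is an associative product
\[
a*b=ab+\sum_{|\alpha|>0}\tau^\alpha\mu_\alpha(a,b),
\]
where the $\mu_\alpha$ are $2$-cochains. The coefficients of $\tau_1,\dots,\tau_N$ are cocycles, and their classes define the \textbf{Kodaira--Spencer map} $K^N\to HH^2(F_K)$. The deformation is called \textbf{universal} if this map is bijective.
\end{definition}

The usual order by order argument shows that every formal deformation of $F_K$ is isomorphic to a pull-back of a universal one. Note also that a deformation of $F$ over $\bbc[[\hbar,\tau_1,\dots,\tau_N]]$ which reduces to $F_\hbar$ at $\tau=0$ gives a deformation of $F_K$.

\begin{remark}\label{r:morita}
Universality is preserved on passing to a matrix algebra, or to the corner cut out by a lift of an idempotent which generates $F_K$ as a two-sided ideal. Indeed, the Morita isomorphism on $HH^2$ matches the two Kodaira--Spencer maps. Its construction involves only multiplication by finitely many fixed elements, so it applies to continuous cochains.
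\end{remark}

\subsection{Symplectic orbifolds}

The following holds until the end of Section \ref{s:main}.

\begin{assumption}\label{a:X}
The variety $X$ is irreducible, quasi-projective, normal and Cohen--Macaulay. Its singular locus has codimension at least $4$, its smooth locus $X_\reg$ carries an algebraic symplectic form $\omega$, and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. The finite group $G$ acts faithfully on $X$ and preserves $\omega$.
\end{assumption}

The conditions on $X$ hold for every irreducible smooth affine symplectic variety. By the Grauert--Riemenschneider theorem, they also hold for every projective symplectic resolution of an affine variety. Let $p\colon X\to Z=X/G$ be the quotient map, and put
\[
\cB=p_*\cO_X\rtimes G,\qquad e=\frac1{|G|}\sum_{g\in G}g .
\]
Then $e\cB e=\cO_Z$, which is a sheaf of Poisson algebras. When $X$ is affine we write $B=\cO(X)\rtimes G$. Since $H^1(Z,\cB)=0$, the idempotent $e$ lifts to a global idempotent $e_R$ of any deformation $\cB_R$. We call $e_R\cB_Re_R$ the \textbf{spherical subalgebra}. By (D2), it is a deformation of $\cO_Z$ which is well defined up to isomorphism.

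\begin{definition}
A \textbf{quantisation} of $\cB$, or of $B$, is a deformation over $\bbc[[\hbar]]$ such that $\hbar^{-1}[-,-]$ on its spherical subalgebra reduces to the Poisson bracket of $Z$.
\end{definition}

For example, $Q\rtimes G$ is a quantisation of $B$ whenever $Q$ is a $G$-equivariant quantisation of $\cO(X)$. For a linear action, so is the completed symplectic reflection algebra with parameters $t=\hbar$ and $c\in\hbar\,\bbc[[\hbar]]$.

\begin{definition}
Let $\mathfrak c$ be the space of $G$-invariant functions on the set of pairs $(g,F)$, where $g\in G$ and $F$ is a component of $X_\reg^{\,g}$ of codimension $2$. We put
\[
\HCR(X/G)=H^2(X_\reg,\bbc)^G\oplus\mathfrak c .
\]
\end{definition}

For smooth $X$ this is the second Chen--Ruan cohomology group, because the age of a symplectic automorphism along a fixed component is half the codimension of that component.

\subsection{The period map}

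Let $(Y,\omega)$ be a smooth symplectic variety, and let $\Lambda$ be an Artinian local $\bbc$-algebra with residue field $\bbc$. A \textbf{$\Lambda$-quantisation} of $Y$ is a deformation $\cD$ of $\cO_Y$ over $\Lambda[[\hbar]]$, together with an isomorphism of deformations $\cD/\hbar\cD\cong\cO_Y\otimes\Lambda$ under which $\hbar^{-1}[-,-]$ becomes the $\Lambda$-bilinear extension of the Poisson bracket. The next statement is \cite[Theorem 1.8]{BK04}, applied to the family $Y\times\Spec\Lambda\to\Spec\Lambda$.

\begin{theorem}[Bezrukavnikov--Kaledin]\label{t:BK}
Suppose that $H^1(Y,\cO_Y)=H^2(Y,\cO_Y)=0$. The period map is a bijection, natural in $\Lambda$, from the set of isomorphism classes of $\Lambda$-quantisations of $Y$ onto
\[
[\omega]+\hbar\,\big(H^2(Y,\bbc)\otimes\Lambda\big)[[\hbar]].
\]
\end{theorem}

\section{Deformations along homological epimorphisms}\label{s:epi}

\begin{definition}[\cite{GL91}]
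A homomorphism of algebras $\phi\colon F\to E$ is a \textbf{homological epimorphism} if multiplication $E\ltimesd_FE\to E$ is a quasi-isomorphism.
\end{definition}

Compositions of homological epimorphisms are again such. If $\cF$ is a quasi-coherent sheaf of algebras and $U'\subset U$ are affine open sets, then $\cF(U)\to\cF(U')$ is flat and is a homological epimorphism.

\begin{lemma}\label{l:HH}
Let $\phi\colon F\to E$ be a homological epimorphism and let $M$ be an $E$-bimodule. Then $\phi^*\colon HH^n(E,M)\to HH^n(F,M)$ is bijective for all $n$, and so is $\phi^*\colon\Der(E,M)\to\Der(F,M)$.
\end{lemma}

\begin{proof}
Write $E^{\mathrm e}=E\otimes E^{\mathrm{op}}$. We have $E^{\mathrm e}\ltimesd_{F^{\mathrm e}}F=E\ltimesd_FE=E$, so the first claim follows by adjunction. The second follows from the first by applying the five lemma to the exact sequence $0\to HH^0\to M\to\Der\to HH^1\to0$.
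\end{proof}

\begin{lemma}\label{l:etale}
Let $\phi\colon F\to E$ be a homological epimorphism, let $R$ be Artinian and let $F_R$ be a deformation of $F$.
\begin{itemize}
\item[(a)] There are a deformation $E_R$ of $E$ and an $R$-algebra homomorphism $f\colon F_R\to E_R$ lifting $\phi$.
\item[(b)] Let $(E_R,f)$ be any such pair, let $\psi\colon E\to E'$ be a homomorphism and let $E'_R$ be a deformation of $E'$. Every $R$-algebra homomorphism $h\colon F_R\to E'_R$ lifting $\psi\phi$ is of the form $gf$ for a unique $R$-algebra homomorphism $g\colon E_R\to E'_R$ lifting $\psi$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by induction on the length of $R$. Choose $0\neq\eta\in\fm$ with $\fm\eta=0$, and assume both statements over $\bar R=R/(\eta)$. Recall that flat $R$-modules are free. We write $\delta$ for the Hochschild differential.

(a) Lift $E_{\bar R}$ to a free $R$-module $E_R$ with an $R$-bilinear product $*$, and lift the homomorphism $F_{\bar R}\to E_{\bar R}$ to an $R$-linear map $f$. Define cochains $a$ of $E$ and $b$ of $F$, both with values in $E$, by
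\[
(u*v)*w-u*(v*w)=\eta\,a(u,v,w),\qquad f(xy)-f(x)*f(y)=\eta\,b(x,y).
\]
Then $a$ is a cocycle, and expanding $f((xy)z)=f(x(yz))$ gives $\phi^*a=\delta b$. Adding $\eta m$ to the product replaces $(a,b)$ by $(a-\delta m,\,b-\phi^*m)$. Adding $\eta k$ to $f$ replaces $b$ by $b-\delta k$.

Since $\phi^*$ is injective on $HH^3$, we can arrange that $a=0$. Then $b$ is a cocycle. Since $\phi^*$ is surjective on $HH^2$, we have $b=\phi^*m+\delta k$ for some cocycle $m$ and some cochain $k$. So we can also arrange that $b=0$. The element $f(1)$ is then an idempotent lifting $1$, hence is a unit element of $E_R$.

(b) Lift the solution over $\bar R$ to an $R$-linear map $g$, and write
\[
g(uv)-g(u)g(v)=\eta\,b(u,v),\qquad gf-h=\eta\,k .
\]
Then $b$ is a cocycle of $E$ with values in $E'$, and $\phi^*b=-\delta k$. Since $\phi^*$ is injective on $HH^2$, we can correct $g$ so that $b=0$. Now $k$ is a derivation $F\to E'$, which extends to a derivation $\tilde k\colon E\to E'$. The map $g-\eta\tilde k$ is a solution. Two solutions agree modulo $\eta$, so they differ by $\eta$ times a derivation of $E$ which vanishes on $\phi(F)$. This derivation is zero by Lemma \ref{l:HH}.
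\end{proof}

\begin{proposition}\label{p:sections}
Let $\cF$ be a quasi-coherent sheaf of algebras on a variety $T$ with $H^1(T,\cF)=0$, and put $F=\cF(T)$. Suppose that the topology of $T$ has a basis $\mathscr U$ of affine open sets such that $F\to\cF(U)$ is a homological epimorphism for all $U\in\mathscr U$. Then taking global sections is an equivalence from the groupoid of deformations of $\cF$ over $R$ to the groupoid of deformations of $F$ over $R$.
\end{proposition}

\begin{proof}
By (D3), the sections of a deformation $\cF_R$ over $T$, or over any $U\in\mathscr U$, form a deformation of the corresponding algebra. As this commutes with base change, we may assume that $R$ is Artinian.

By Lemma \ref{l:etale}(b), an isomorphism $\cF_R(T)\to\cF'_R(T)$ extends uniquely to an isomorphism $\cF_R(U)\to\cF'_R(U)$ for each $U\in\mathscr U$. By uniqueness, these extensions commute with restriction. Hence the functor is fully faithful.

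Now let $F_R$ be a deformation of $F$. For each $U\in\mathscr U$, choose a homomorphism from $F_R$ to a deformation of $\cF(U)$, as in Lemma \ref{l:etale}(a). By part (b), these deformations form a presheaf on $\mathscr U$, with uniquely determined restriction maps that are compatible with the maps from $F_R$. Let $\cF_R$ be the associated sheaf. Its stalks are filtered colimits of flat $R$-modules and it reduces to $\cF$, so it is a deformation of $\cF$. The resulting homomorphism $F_R\to\cF_R(T)$ is an isomorphism by (D1).
\end{proof}

In particular, when $X$ is affine, deformations of the sheaf $\cB$ and of the algebra $B$ are the same thing.

\section{McKay correspondence for deformations}\label{s:McKay}

\subsection{The resolution in codimension two}

The fixed locus in $X_\reg$ of a subgroup of $G$ is a symplectic submanifold, so its components have even codimension. Define
\[
X^\circ=\{x\in X_\reg\mid \operatorname{codim}\,(T_xX)^{G_x}\leq2\},\qquad Z^\circ=X^\circ/G .
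\]
The set $X^\circ$ is open and \emph{its complement has codimension at least $4$}. Since $X$ is Cohen--Macaulay, the local cohomology of $\cO_X$ along this complement vanishes in degrees at most $3$. Thus, for every open set $X_1\subset X$,
\begin{equation}\label{e:depth}
H^i(X_1\cap X^\circ,\cO_X)=H^i(X_1,\cO_X)\qquad(i=0,1,2).
\end{equation}

Let $Y$ be the $G$-Hilbert scheme of $X^\circ$, that is, the closure of the set of free orbits in the Hilbert scheme of subschemes of length $|G|$. Let $\pi\colon Y\to Z^\circ\subset Z$ be the natural map and let $P$ be the tautological bundle. The fibre of $P$ at a subscheme is the coordinate ring of that subscheme, which is a regular representation of $G$. Put
\[
\cE=\sEnd_{\cO_Y}(P).
\]
The action of functions and of $G$ on $P$ gives a homomorphism $\cB\to\pi_*\cE$. We have $eP=\cO_Y$, so that $e\cE e=\cO_Y$ and $\cE e=P$.

\begin{lemma}\label{l:tilting}
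The map $Y\to Z^\circ$ is a projective crepant resolution, and $\omega$ induces a symplectic form on $Y$. If $Z'\subset Z^\circ$ is affine and open, then $P^\vee$ is a tilting bundle on $Y'=\pi^{-1}(Z')$ with $\cE(Y')=\cB(Z')$. That is, $H^i(Y',\cE)=0$ for $i>0$, and the functor
\[
\mathbf R\Gamma(Y',P\otimes-)\colon D_{\mathrm{qc}}(Y')\longrightarrow D(\cB(Z'))
\]
is an equivalence with inverse $P^\vee\ltimesd_{\cB(Z')}-$.
\end{lemma}

\begin{proof}
The formation of $Y$ and $P$ commutes with \'etale base change on $Z^\circ$. The following properties can be checked \'etale locally on $Z^\circ$:
\begin{itemize}
\item $Y\to Z^\circ$ is a crepant resolution;
\item $\cB\to\mathbf R\pi_*\cE$ is a quasi-isomorphism over $Z^\circ$;
\item $\mathbf R\pi_*(P\otimes-)$ kills no non-zero object of $D_{\mathrm{qc}}$.
\end{itemize}
By Luna's slice theorem \cite{Lu73}, we may therefore replace $X^\circ$ by $G\times_\Gamma(\bbc^2\times\bbc^k)$, where $\Gamma\subset SL_2(\bbc)$ acts trivially on $\bbc^k$. Induction from $\Gamma$ to $G$ does not change $Y$. It replaces $P$ by a sum of copies of itself and $\cB$ by a matrix algebra over itself. The factor $\bbc^k$ splits off. We are left with $\Gamma$ acting on $\bbc^2$, where the three properties are the theorems of Ito--Nakamura \cite{IN99} and Kapranov--Vasserot \cite{KV00}.

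The last two properties say that $P^\vee$ is a tilting bundle on $Y'$, and the equivalence is then standard \cite{HV07}. Finally, $\omega$ extends to a regular form on $Y$ by \cite[Proposition 2.4]{Be00}, and this form is non-degenerate because the resolution is crepant.
\end{proof}

Combining the lemma with \eqref{e:depth}, we find, for every open set $Z_1\subset Z$,
\begin{equation}\label{e:cohE}
H^i(\pi^{-1}(Z_1),\cE)=H^i(Z_1,\cB)\qquad(i=0,1,2).
\end{equation}
In particular, $\pi_*\cE=\cB$ and $R^1\pi_*\cE=0$ on the whole of $Z$. Assumption \ref{a:X} now gives
\begin{equation}\label{e:vanish}
H^1(Y,\cE)=H^2(Y,\cE)=0,\qquad H^1(Y,\cO_Y)=H^2(Y,\cO_Y)=0,
\end{equation}
where the second statement holds because $\cO_Y=e\cE e$ is a direct summand of $\cE$.

\begin{lemma}\label{l:H2}
There is an isomorphism $H^2(Y,\bbc)\cong\HCR(X/G)$, which is the pull-back on the summand $H^2(X_\reg,\bbc)^G$.
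\end{lemma}

\begin{proof}
We have $H^2(Z^\circ,\bbc)=H^2(X^\circ,\bbc)^G=H^2(X_\reg,\bbc)^G$. The non-trivial fibres of $\pi$ are trees of projective lines, so $R^1\pi_*\bbc=0$ on $Z^\circ$. The Leray spectral sequence gives an exact sequence
\[
0\to H^2(Z^\circ,\bbc)\to H^2(Y,\bbc)\to H^0(Z^\circ,R^2\pi_*\bbc).
\]
The last space consists of the monodromy invariant functions on the set of exceptional curves. Its dimension is the number of irreducible exceptional divisors. The classes of these divisors map to a basis of it, because Cartan matrices are non-degenerate. Hence $H^2(Y,\bbc)$ is the direct sum of $H^2(Z^\circ,\bbc)$ and of a space with the exceptional divisors as a basis.

Let $F$ be a fixed component of codimension $2$, with pointwise stabiliser $\Gamma_F$. By \cite{IN99}, the exceptional curves over a point of the connected set $F\cap X^\circ$ are labelled naturally by the non-trivial irreducible characters $\chi$ of $\Gamma_F$. So the exceptional divisors correspond to the $G$-orbits of pairs $(F,\chi)$. The restrictions of these characters to $\Gamma_F\setminus\{1\}$ form a basis of the class functions on that set. This identifies the second summand with $\mathfrak c$.
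\end{proof}

\begin{lemma}\label{l:epi}
Suppose that $X$ is affine. Let $U\subset Y$ be an affine open set such that $\pi(U)$ lies in an affine open set $Z'\subset Z^\circ$. Then $B\to\cE(U)$ is a homological epimorphism.
\end{lemma}

\begin{proof}
Put $B'=\cB(Z')$ and let $j\colon U\to Y'=\pi^{-1}(Z')$ be the inclusion. The equivalence of Lemma \ref{l:tilting} sends $j_*(P^\vee|_U)$ to $\cE(U)$. Hence the evaluation map
\[
P^\vee\ltimesd_{B'}\cE(U)\longrightarrow j_*(P^\vee|_U)
\]
is a quasi-isomorphism. Tensoring with $P$ and taking sections over $U$ shows that multiplication $\cE(U)\ltimesd_{B'}\cE(U)\to\cE(U)$ is a quasi-isomorphism. Thus $B'\to\cE(U)$ is a homological epimorphism, and so is $B\to B'$.
\end{proof}

\subsection{Comparison of the deformations}

\begin{theorem}\label{t:McKay}
There is a bijection, natural in $R$, between the isomorphism classes of deformations $\cB_R$ of $\cB$ and those of deformations $\cO_R$ of the sheaf of algebras $\cO_Y$. It is given by
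\[
\cB_R=\pi_*\sEnd_{\cO_R}(P_R),
\]
where $P_R$ is the unique locally free right $\cO_R$-module lifting $P$. The spherical subalgebra of $\cB_R$ is $\pi_*\cO_R$.
\end{theorem}

\begin{proof}
We first compare $\cB$ with $\cE$. By \eqref{e:cohE} and (D3), the functor $\pi_*$ sends deformations of $\cE$ to deformations of $\cB$. Let $Z_1\subset Z$ be affine and open. Proposition \ref{p:sections} applies to $\cB$ on $Z_1$. It also applies to $\cE$ on $\pi^{-1}(Z_1)$, by \eqref{e:cohE} and by Lemma \ref{l:epi} for the affine variety $p^{-1}(Z_1)$. In both cases the algebra of global sections is $\cB(Z_1)$. Therefore $\pi_*$ is an equivalence of groupoids over each affine open subset of $Z$. Deformations of sheaves and their isomorphisms can be glued, so $\pi_*$ is an equivalence over $Z$.

We now compare $\cE$ with $\cO_Y$. Let $\cE_R$ be a deformation of $\cE$. By \eqref{e:vanish}, (D2) and (D3), the idempotent $e$ lifts to a global idempotent $e_R$ of $\cE_R$. The sheaf $\cO_R=e_R\cE_Re_R$ is a deformation of $\cO_Y$, whose isomorphism class does not depend on the lift. The right $\cO_R$-module $\cE_Re_R$ is flat over $R$ and reduces to $P$. It is therefore locally free, since a local basis of $P$ lifts to a basis. By (D1), left multiplication is an isomorphism
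\begin{equation}\label{e:recover}
\cE_R\cong\sEnd_{\cO_R}(\cE_Re_R).
\end{equation}

Conversely, let $\cO_R$ be a deformation of $\cO_Y$, and write $P=\cO_Y\oplus P'$ with $P'=(1-e)P$. We lift locally free modules along successive small extensions of the base, by lifting their transition matrices. The obstruction to lifting $P'$ lies in $H^2(Y,\sEnd P')$, which is a direct summand of $H^2(Y,\cE)$. The obstruction to lifting an isomorphism between two lifts of $P$ lies in $H^1(Y,\cE)$. Both groups vanish by \eqref{e:vanish}. So $P$ has a lift of the form $P_R=\cO_R\oplus P'_R$, and any two lifts of $P$ are isomorphic by an isomorphism reducing to the identity.

The sheaf $\sEnd_{\cO_R}(P_R)$ is a deformation of $\cE$. The projection onto the first summand lifts $e$, and its corner is $\cO_R$. Hence the map $\cE_R\mapsto\cO_R$ is surjective on isomorphism classes. It is injective by \eqref{e:recover} and the uniqueness of $P_R$. All these constructions commute with base change in $R$, and $e_R(\pi_*\cE_R)e_R=\pi_*\cO_R$.
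\end{proof}

As a first consequence, the description in \cite{EG02} of the centre of a symplectic reflection algebra at $t=0$ extends to our setting.

\begin{corollary}
Let $X$ be affine, and let $B_R$ correspond to $\cO_R$. The spherical subalgebra of $B_R$ is commutative if and only if $\cO_R$ is commutative. In that case $B_R$ is a finite module over its centre, and $z\mapsto ze_R$ is an isomorphism from the centre onto the spherical subalgebra.
\end{corollary}

\begin{proof}
The spherical subalgebra is $\cO_R(Y)$. Suppose that it is commutative and that $\cO_R$ is commutative modulo $\fm^n$. Modulo $\fm^{n+1}$, the commutator is a biderivation of $\cO_Y$ with values in $\cO_Y\otimes\fm^n/\fm^{n+1}$. It vanishes on $\cO(Z)$, so it is zero because $\pi$ is birational. By induction, $\cO_R$ is commutative. The converse is clear.

If $\cO_R$ is commutative, then $\cO_R(Y)$ acts on $P_R$ by scalars. This makes it a central subalgebra of $B_R$ which deforms $\cO(Z)$, the centre of $B$. The leading term of a central element of $B_R$ lies in $\cO(Z)\otimes\fm^n/\fm^{n+1}$ for some $n$. Subtracting lifts of leading terms shows that $\cO_R(Y)$ is the whole centre. Finally, lifts of generators of the $\cO(Z)$-module $B$ generate $B_R$ over $\cO_R(Y)$, by completeness.
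\end{proof}

\section{The conjecture of Dolgushev and Etingof}\label{s:main}

We first classify the quantisations.

\begin{theorem}\label{t:class}
Under Assumption \ref{a:X}, the isomorphism classes of quantisations of $\cB=p_*\cO_X\rtimes G$ are in bijection with
\[
[\omega]+\hbar\,\HCR(X/G)[[\hbar]] .
\]
The bijection sends a quantisation to the period of the corresponding quantisation of $Y$.
\end{theorem}

\begin{proof}
Let $\cB_\hbar$ be a deformation over $\bbc[[\hbar]]$, and let $\cD$ be the corresponding deformation of $\cO_Y$. The commutator in $\cD$ induces a Poisson bracket on $Y$. Its restriction to $\cO_Z=\pi_*\cO_Y$ is the bracket induced by the spherical subalgebra $\pi_*\cD$. As $\pi$ is birational, each of these brackets determines the other. Hence $\cB_\hbar$ is a quantisation if and only if $\cD$ is a $\bbc$-quantisation of $(Y,\omega)$. By \eqref{e:vanish}, Theorem \ref{t:BK} applies to $Y$, and the result follows from Theorem \ref{t:McKay} and Lemma \ref{l:H2}.
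\end{proof}

\begin{theorem}\label{t:unobs}
Let $X$ be affine, let $B_\hbar$ be any quantisation of $\cO(X)\rtimes G$, and put $B_K=B_\hbar[\hbar^{-1}]$. The deformations of $B_K$ are unobstructed. That is, for any classes $\xi_1,\dots,\xi_N\in HH^2(B_K)$, there is a deformation of $B_K$ over $K[[\tau_1,\dots,\tau_N]]$ whose Kodaira--Spencer map sends the $i$-th basis vector to $\xi_i$.
\end{theorem}

\begin{proof}
Choose cocycles $\mu_i$ representing the classes $\xi_i$. Rescaling the variables $\tau_i$ by a power of $\hbar$ is an automorphism of $K[[\tau]]$. So we may assume that each $\mu_i$ maps $B_\hbar\times B_\hbar$ into $\hbar^2B_\hbar$. Put $\Lambda_n=\bbc[\tau_1,\dots,\tau_N]/(\tau_1,\dots,\tau_N)^n$. The product
\[
a*b=ab+\sum_i\tau_i\,\mu_i(a,b)
\]
on $B_\hbar\otimes\Lambda_2$ defines a deformation $B^{(2)}$ of $B$ over $\Lambda_2[[\hbar]]$. By our choice of the $\mu_i$,
\[
B^{(2)}/\hbar^2B^{(2)}=(B_\hbar/\hbar^2B_\hbar)\otimes\Lambda_2 .
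\]

Let $\cD$ and $\cD^{(2)}$ be the deformations of $\cO_Y$ which correspond to $B_\hbar$ and $B^{(2)}$ under Theorem \ref{t:McKay}. By naturality, $\cD^{(2)}/\hbar^2\cD^{(2)}\cong(\cD/\hbar^2\cD)\otimes\Lambda_2$. We saw in the previous proof that $\cD$ is a $\bbc$-quantisation of $Y$. The isomorphism therefore gives $\cD^{(2)}$ the structure of a $\Lambda_2$-quantisation.

The period of $\cD^{(2)}$ lies in $[\omega]+\hbar(H^2(Y,\bbc)\otimes\Lambda_2)[[\hbar]]$. Choose compatible lifts of this period to all the rings $\Lambda_n$. By Theorem \ref{t:BK}, they are the periods of $\Lambda_n$-quantisations $\cD^{(n)}$, and $\cD^{(n+1)}$ reduces to a quantisation isomorphic to $\cD^{(n)}$. Applying Theorem \ref{t:McKay} again, we obtain deformations $B^{(n)}$ of $B$ over $\Lambda_n[[\hbar]]$, beginning with $B^{(2)}$, and isomorphisms
\[
B^{(n+1)}\otimes_{\Lambda_{n+1}}\Lambda_n\cong B^{(n)}\qquad(n\geq2).
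\]
The inverse limit is a deformation of $B$ over $\bbc[[\hbar,\tau_1,\dots,\tau_N]]$ which extends $B^{(2)}$. It gives the required deformation of $B_K$.
\end{proof}

Now let $X$ be smooth and affine, and let $Q$ be a $G$-equivariant quantisation of $\cO(X)$. It is shown in \cite{DE05} that $Q_K\rtimes G$ is Morita equivalent to its spherical subalgebra $Q_K^G$, and that
\begin{equation}\label{e:DE}
HH^2(Q_K^G)\cong HH^2(Q_K\rtimes G)\cong\HCR(X/G)\otimes K .
\end{equation}

\begin{corollary}[Conjecture of Dolgushev and Etingof]\label{c:DE}
The algebras $Q_K\rtimes G$ and $Q_K^G$ have universal deformations, parametrised by the formal neighbourhood of zero in $\HCR(X/G)\otimes K$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:unobs} to the quantisation $Q\rtimes G$ and to a basis of the finite-dimensional space \eqref{e:DE}. This gives a universal deformation of $Q_K\rtimes G$. By Remark \ref{r:morita}, its spherical subalgebra is a universal deformation of $Q_K^G$.
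\end{proof}

\section{Angular momentum algebras}\label{s:dunkl}

In this section we identify the universal deformation for the orbit of angular momenta. Let $V=\bbc^d$ with $d\geq5$, and let $W$ be a finite subgroup of the real orthogonal group which contains $(-1)_V$. We do not require $W$ to be generated by reflections. A reflection group $W_1$ which does not contain $(-1)_V$ is included by taking $W=\pm W_1$. Put $G=W/\{\pm1\}$, and let $N$ be the number of conjugacy classes of reflections in $W$.

\subsection{The Dunkl angular momentum algebra}

Let $t$ be an indeterminate and let $c$ be a family of $N$ indeterminates, one for each class. The rational Cherednik algebra $\rca_{t,c}$ is generated over $\bbc[t,c]$ by $W$ and two families $x_1,\dots,x_d$ and $y_1,\dots,y_d$. Each family commutes and spans a copy of $V$, and
\[
[y_i,x_j]=S_{ij}:=t\delta_{ij}-2\sum_sc_s\,\alpha_{s,i}\,\alpha_{s,j}\,s .
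\]
Here $s$ runs over the reflections of $W$, and $\alpha_s$ is a unit root of $s$. By the PBW theorem \cite{EG02}, $\rca_{t,c}$ is free over $\bbc[t,c]$.

The group $SL_2(\bbc)$ acts on $\rca_{t,c}$ through the pairs $(x_i,y_i)$. The Dunkl angular momentum algebra is the ring of invariants $\ama_{t,c}=\rca_{t,c}^{SL_2}$. It is flat over $\bbc[t,c]$ and reduces modulo $(t,c)$ to $\bbc[V\oplus V]^{SL_2}\rtimes W$. It is generated by $W$ and the elements $M_{ij}=x_iy_j-x_jy_i$, which satisfy
\begin{equation}\label{e:MM}
[M_{ij},M_{kl}]=M_{il}S_{jk}+M_{jk}S_{il}-M_{ik}S_{jl}-M_{jl}S_{ik}
\end{equation}
(see \cite{FH15,BFH23}). Write $x^2=\sum_ix_i^2$, $y^2=\sum_iy_i^2$ and $h=\frac12\sum_i(x_iy_i+y_ix_i)$. The shifted Casimir element
\[
\Theta=h^2-\tfrac12(x^2y^2+y^2x^2)+t^2
\]
is central in $\ama_{t,c}$, and so is $(-1)_V$. At $c=0$ we have $\Theta=\frac14t^2(d-2)^2-\sum_{i<j}M_{ij}^2$.

\begin{definition}
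Let $R=\bbc[[\hbar,c,\nu]]$ and $\lambda=1+\nu$, and put $t=\hbar$. We denote by $\widehat\ama$ the $\fm$-adic completion of
\[
\big(\ama_{t,c}\otimes_{\bbc[t,c]}R\big)\big/\big(\Theta-\lambda^2,\ (-1)_V-1\big).
\]
We also put $X=\{M\in\bigwedge^2V\mid M\wedge M=0,\ \sum_{i<j}M_{ij}^2=-1\}$.
\end{definition}

The element $(-1)_V$ is a central involution, and $\Theta-\lambda^2$ is not a zero divisor modulo $\fm$. Hence $\widehat\ama$ is a deformation of $\cO(X)\rtimes G$ over $R$. At $c=0$ it has the form $Q_\nu\rtimes G$, where $Q_\nu$ is the closed subalgebra generated by the $M_{ij}$. Setting $\nu=0$ gives a $G$-equivariant quantisation $Q$ of $X$. This is the undeformed angular momentum algebra with a fixed value of the Casimir element.

\begin{lemma}\label{l:count}
The variety $X$ is smooth, affine and symplectic, $G$ acts faithfully on it, and $\dim\HCR(X/G)\leq N+1$.
\end{lemma}

\begin{proof}
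The points of $X$ are the bivectors $\sqrt{-1}\,u\wedge v$, where $u,v$ is an orthonormal basis of a non-degenerate plane $\Pi\subset V$. So $X$ is the coadjoint orbit $SO_d/(SO_2\times SO_{d-2})$. It spans $\bigwedge^2V$, on which $G$ acts faithfully. It retracts onto the Grassmannian of oriented real planes, which is a quadric of dimension $d-2\geq3$. Thus $\dim H^2(X,\bbc)=1$.

Suppose that $w\in W$ fixes a point with plane $\Pi$. Then $w$ has eigenvalues $\zeta,\zeta^{-1}$ on $\Pi$. These two numbers have the same multiplicity $m$ as eigenvalues of $w$ on $\Pi^\perp$. The tangent space $\Hom(\Pi,\Pi^\perp)$ has dimension $2(d-2)$, and its fixed subspace has dimension $2m$. So the codimension is $2$ exactly when $m=d-3$.

If $\zeta\neq\pm1$, then $2m\leq d-2$, which is incompatible with $m=d-3$ and $d\geq5$. Hence, in codimension $2$, one of $\pm w$ is a reflection and $\Pi$ lies in its mirror. The points with $\Pi$ in a given mirror form a single orbit of $SO_{d-1}$, which is connected. Therefore $\dim\mathfrak c=N$.
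\end{proof}

\begin{theorem}\label{t:AMA}
For $d\geq5$, the algebra $\widehat\ama$ defines a universal deformation of $Q_K\rtimes G$ over $K[[c,\nu]]$.
\end{theorem}

\begin{proof}
By \eqref{e:DE} and Lemma \ref{l:count}, it suffices to show that the Kodaira--Spencer map is injective. Suppose that it kills $(\dot c,\dot\nu)\in K^N\oplus K$.

Assume first that $\dot c\neq0$. After rescaling, $\dot c$ has entries in $\bbc[[\hbar]]$, and $\dot c_s\not\equiv0$ modulo $\hbar$ for some reflection $s$. Restricting cochains to $Q$ and taking the coefficient of $s$ defines a map
\[
r_s\colon HH^2(Q\rtimes G)\to HH^2(Q,Qs).
\]
It kills the class of the direction $\nu$, because the deformation in that direction is $Q_\nu\rtimes G$. So, if $\mu$ is a cocycle for the direction $\dot c$, then $r_s[\mu]$ is killed by a power of $\hbar$.

Now $HH^1(\cO(X),\cO(X)s)=\Ext^1_{X\times X}(\cO_\Delta,\cO_{\mathrm{graph}(s)})$. This group vanishes, because the diagonal $\Delta$ meets the smooth graph of $s$ in codimension $2$. By the long exact sequence for multiplication by $\hbar$, the module $HH^2(Q,Qs)$ has no $\hbar$-torsion. Thus $r_s[\mu]=0$. Modulo $\hbar$, the $s$-component of $\mu$ on $\cO(X)$ is therefore the coboundary of a cochain $a\mapsto f(a)s$. Hence the coefficient of $s$ in $\mu(a,b)-\mu(b,a)$ is, modulo $\hbar$,
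\[
(a-s(a))f(b)-(b-s(b))f(a),
\]
and this function vanishes on $X^s$.

On the other hand, choose an orthonormal basis whose first vector is $\alpha_s$. Choose also a module isomorphism $\widehat\ama\cong(Q\rtimes G)[[c,\nu]]$ which preserves the elements $M_{ij}g$, and use it to compute $\mu$. By \eqref{e:MM}, the coefficient of $s$ in $\mu(M_{12},M_{13})-\mu(M_{13},M_{12})$ is $2\dot c_sM_{23}$. This does not vanish on $X^s$ modulo $\hbar$, which is a contradiction. So $\dot c=0$.

Assume now that $\dot\nu\neq0$. Restricting to $Q_K$ and taking the coefficient of $1\in G$ shows that $Q_\nu[\hbar^{-1}]$ is a trivial deformation modulo $\nu^2$. The elements $\hbar^{-1}M_{ij}$ then define a Lie algebra homomorphism $\mathfrak{so}_d\to Q_K[\nu]/(\nu^2)$, whose term of order $\nu$ is a $1$-cocycle. As an $\mathfrak{so}_d$-module, $Q\cong\cO(X)[[\hbar]]$ is a product of locally finite modules. So $H^1(\mathfrak{so}_d,Q_K)=0$ by Whitehead's lemma, and the homomorphism is conjugate to the undeformed one. It follows that the scalar $\sum_{i<j}M_{ij}^2$ is independent of $\nu$ modulo $\nu^2$. But this scalar equals $\frac14\hbar^2(d-2)^2-(1+\nu)^2$. This contradiction finishes the proof.
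\end{proof}

\begin{remark}
The bound on $d$ cannot be dropped. For $d=4$, a rotation through the same angle, different from $0$ and $\pi$, in two orthogonal planes has a fixed component of codimension $2$ in $X$. If $W$ contains such a rotation, Corollary \ref{c:DE} produces deformations beyond the Dunkl family.
\end{remark}

\subsection{The Dunkl total angular momentum algebra}

Let $\clif$ be the Clifford algebra with generators $\gamma_1,\dots,\gamma_d$ and relations $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$. The Dunkl total angular momentum algebra $O_{t,c}$ is the supercentraliser in $\rca_{t,c}\otimes\clif$ of the odd elements $\sum_ix_i\gamma_i$ and $\sum_iy_i\gamma_i$. It is contained in $\ama_{t,c}\otimes\clif$. By \cite{Os21,CDO24}, it contains the elements $w\otimes\tilde w$, where $\tilde w$ is a lift of $w\in W$ to the Pin group, and elements $O_{ij}$ and $O_{ijk}$ with
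\[
O_{ij}\equiv M_{ij},\qquad O_{ijk}\equiv M_{ij}\gamma_k-M_{ik}\gamma_j+M_{jk}\gamma_i\pmod{(t,c)}.
\]
If $\mathcal S$ is the Scasimir element of $\mathfrak{osp}(1|2)$, then
\[
\mathsf D:=t(\mathcal S-\tfrac12)=\tfrac12t(d-2)-\sum_sc_ss-\sum_{i<j}M_{ij}\gamma_i\gamma_j
\]
lies in $\ama_{t,c}\otimes\clif$ and commutes with $O_{t,c}$. The formula for $\mathcal S^2$ in \cite[Section 2]{CDO24} reads $\mathsf D^2=\Theta$. Hence
\[
\epsilon=\tfrac12(1+\lambda^{-1}\mathsf D)
\]
is an idempotent of $\widehat\ama\otimes\clif$, and $a\mapsto a\epsilon$ is a homomorphism from $O_{t,c}$ to the corner of $\epsilon$.

\begin{definition}
We denote by $\widehat O$ the closed $R$-subalgebra of $\epsilon(\widehat\ama\otimes\clif)\epsilon$ generated by the image of $O_{t,c}$.
\end{definition}

Thus $\widehat O$ is the completed total angular momentum algebra with a fixed central character. The generator $\mathcal S\,(-1)_V$ of the centre found in \cite{CDO24} takes the value $\lambda/\hbar+\frac12$ in it.

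\begin{proposition}\label{p:corner}
We have $\widehat O=\epsilon(\widehat\ama\otimes\clif)\epsilon$, and $\epsilon$ generates $\widehat\ama\otimes\clif$ as a two-sided ideal.
\end{proposition}

\begin{proof}
By completeness it suffices to prove both statements modulo $\fm$. There $\epsilon$ becomes $\epsilon_0=\frac12(1-\sum_{i<j}M_{ij}\gamma_i\gamma_j)$, an element of $\cO(X)\otimes\clif$. The elements $w\otimes\tilde w$ commute with $\epsilon_0$, and they generate $(\cO(X)\rtimes G)\otimes\clif$ as a module over $\cO(X)\otimes\clif$. The elements $O_{ij}\epsilon_0$ generate $\cO(X)\epsilon_0$. It remains to show that the $O_{ijk}\epsilon_0$ generate the $\cO(X)$-algebra $\epsilon_0(\cO(X)\otimes\clif)\epsilon_0$, and that $\epsilon_0$ generates $\cO(X)\otimes\clif$ as an ideal.

By Nakayama's lemma, both claims can be checked in the fibres over points of $X$. By equivariance under the spin group, it is enough to take the point with $M_{12}=\sqrt{-1}$ and all other coordinates zero. There $\epsilon_0=\frac12(1-\sqrt{-1}\,\gamma_1\gamma_2)$. The algebra $\epsilon_0\clif\epsilon_0$ is generated by the elements $\gamma_k\epsilon_0$ with $k\geq3$, and $O_{12k}=\sqrt{-1}\,\gamma_k$. Moreover, $\epsilon_0+\gamma_1\epsilon_0\gamma_1=1$. This proves both claims.
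\end{proof}

\begin{corollary}\label{c:TAMA}
Let $d\geq5$. If $d$ is even, then $\widehat O$ defines a universal deformation over $K[[c,\nu]]$ of the undeformed total angular momentum algebra $\big(\widehat O/(c,\nu)\big)[\hbar^{-1}]$. If $d$ is odd, then $\widehat O$ is a product of two algebras, and the same statement holds for each factor.
\end{corollary}

\begin{proof}
The algebra $\clif$ is a matrix algebra for even $d$, and a product of two matrix algebras for odd $d$. The result follows from Proposition \ref{p:corner}, Theorem \ref{t:AMA} and Remark \ref{r:morita}.
\end{proof}

\end{document}
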